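\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\MM}{\mathcal M}
\newcommand{\BM}{\overline{\mathcal M}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\Ex}{\mathbf E}
\newcommand{\hS}{\widehat S}
\newcommand{\dv}{\operatorname{div}}

\title[A uniform slope bound in codimension two]{A uniform slope bound for codimension two cycles on moduli spaces of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the pseudoeffective cone of codimension two cycles on $\BM_g$ uniformly in the genus. The class $s\lambda^2-\kappa_2$ is not pseudoeffective if $s<1/2$ and $g\geq 5$, and it is pseudoeffective once $s$ exceeds an absolute constant. By contrast, the slope of effective divisors tends to zero. The obstruction is a nef class of dimension two, which we construct from a correlation function of Liouville conformal field theory. For $g\geq 146$ this class is not a limit of moving surfaces.
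\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\BM_g$ be the moduli space of stable complex curves of genus $g$, with Hodge class $\lambda$, boundary class $\delta$ and Mumford classes $\kappa_i$. This paper concerns the size of its cone of effective codimension two cycles as $g$ grows.

For divisors, the size of the effective cone is measured by the slope
$$s_1(g)=\inf\{s: s\lambda-\delta \text{ is pseudoeffective}\}.$$
The question of whether $s_1(g)$ stays away from zero goes back to Harris and Morrison \cite{HM}, see also \cite{CFM}. Bakker and Grushevsky have just shown that it does not: $s_1(g)$ has order $(\log g)^{-2}$ \cite[Theorem 1.1]{BG}.

In higher codimension, Chen and Coskun \cite{CC} found extremal cycles and pointed out the absence of usable criteria for nefness or pseudoeffectivity. Many more extremal cycles have been found since \cite{Mullane, Blankers, Choi}, and Tarasca has computed Brill--Noether classes in codimension two \cite{Tarasca}. These results describe particular rays and faces. Codimension two is the first in which the interior $\MM_g$ carries two independent stable classes, so it has a slope of its own,
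$$s_2(g)=\inf\{s: s\lambda^2-\kappa_2 \text{ is pseudoeffective}\}.$$
We know of no earlier positive lower bound for $s_2(g)$ that is independent of $g$. Intersecting with a moving surface can never give more than $72/(g-1)$.

\subsection*{Main Results}
Let $g\geq 5$. The constants $C$ in these statements are absolute.
\begin{enumerate}[label={\upshape(\roman*)}]
\item There is a nef class $[\Theta]$ of dimension two on $\BM_g$ such that $0<\lambda^2\cdot[\Theta]\leq 2\kappa_2\cdot[\Theta]$ (Theorems~\ref{thm:nef} and~\ref{thm:lower}).
\item The slope in codimension two satisfies $1/2\leq s_2(g)\leq C$ (Theorems~\ref{thm:lower} and~\ref{thm:upper}).
\item Suppose that $a\lambda^2-b\kappa_2+B$ is pseudoeffective, where $b>0$ and $B$ is a boundary class with coefficients in $[-c,c]$. Then $b\leq 2a+Cc/(\log g)^2$ (Corollary~\ref{cor:coeff}).
\item For $g\geq146$, the class $[\Theta]$ is not in the closed cone generated by surfaces meeting $\MM_g$ (Corollary~\ref{cor:moving}).
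\end{enumerate}

By (iv), the duality between pseudoeffective divisors and moving curves \cite{BDPP} fails for surfaces on $\BM_g$, as it does on certain abelian varieties \cite{DELV}. We do not claim that $1/2$ is optimal, and we do not determine the whole cone.

To construct $\Theta$, we attach to a point $p$ of a curve $C$ the tangent plane to $\MM_g$ spanned by the first two Schiffer variations at $p$. Averaging over $p$ with a positive weight $V(C,p)$ gives a positive form. This form is closed provided that $V$ satisfies a differential equation of order three. That equation turns out to be the level three equation of Belavin, Polyakov and Zamolodchikov \cite{BPZ} at central charge $26$. Liouville theory supplies a positive solution, whose growth at the boundary is just small enough for the form to define a nef class.

Several ingredients come from mathematical physics. The principle that BRST closed states give closed forms on moduli spaces is standard in string theory, and the state behind $\Theta$ is one of those found by Lian and Zuckerman \cite{LZ}, see \cite{AB}. The weight $V$ is modeled on the probabilistic Liouville correlation functions of Guillarmou, Rhodes and Vargas \cite{GRV}. For Ward identities and BPZ equations in probabilistic settings see \cite{KM,KRV,Zhu}. We prove the versions that we need, and assume no conformal field theory.

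Section~\ref{sec:nef} gives a criterion for nefness and Section~\ref{sec:moduli} collects variational formulas. We construct $\Theta$ in Section~\ref{sec:form}, study it at the boundary in Section~\ref{sec:boundary}, and prove the bounds in Section~\ref{sec:cone}.

\section{Preliminaries on nef cycles}
\label{sec:nef}

A class of dimension $k$ is \emph{nef} if it pairs nonnegatively with every subvariety of codimension $k$. For cycle classes, $A\leq B$ means that $B-A$ is pseudoeffective. Multiplication by a nef divisor preserves this order. Numerical and homological equivalence agree in codimension two on smooth projective varieties \cite{Lieberman}, hence on $\BM_g$, which is a finite quotient of one \cite{Looijenga}. So a cohomology class of degree $2\dim\BM_g-4$ defines a numerical class of dimension two.

Let $X$ be a smooth projective variety, or one of the stacks $\BM_g$, $\BM_{g,1}$, and let $D\subset X$ be a normal crossing divisor with equation $s_D$. Near a point of $D$ choose coordinates $q_e,t_j$ with $D=\{\prod q_e=0\}$, and put $\ell_e=-\log|q_e|$. Expand a continuous form on $X\setminus D$ in monomials in $dq_e/q_e$, $dt_j$ and their conjugates. We call the form \emph{tame} if, locally and for some $N,\epsilon>0$, the coefficient of each monomial is
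$$O\Big(\big(\textstyle\sum\ell_e\big)^N\prod|q_e|^{\epsilon}\Big),$$
where the product runs over those $e$ for which $dq_e/q_e$ or its conjugate occurs in the monomial. Smooth forms on $X$ are tame. Tameness is preserved by wedge products, and by pullback under any morphism for which the preimage of $D$ is a normal crossing divisor.

\begin{lemma}
\label{lem:tame}
A closed tame form $\Theta$ has a class $[\Theta]\in H^*(X,\mathbb C)$, compatible with such pullbacks, and $[\xi]\cdot[\Theta]=\int_{X\setminus D}\xi\wedge\Theta$ for every smooth closed form $\xi$.
\end{lemma}

\begin{proof}
The tame forms whose distributional derivative on $X\setminus D$ is tame make up a complex $\mathcal A^\bullet$ of fine sheaves on $X$. In a polydisc, let $m_r$ be dilation by $r\in(0,1]$ and let $E$ be the radial vector field. Under $m_r^*$, each differential in a monomial brings a positive power of $r$. Thus for $\xi\in\mathcal A^k$ with $k>0$ we have $m_r^*\xi\to0$, and $K\xi=\int_0^1m_r^*(\iota_E\xi)\,dr/r$ is tame. Since $\xi=dK\xi+Kd\xi$, the complex is a functorial resolution of $\mathbb C$ containing the de Rham complex.

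Tame forms of top degree are integrable, so it remains to check that $\int d\xi=0$ for a global section $\xi$ of degree $2\dim X-1$. Let $\chi_R=\chi(-\log\|s_D\|/R)$, where $\chi$ is a compactly supported cutoff equal to $1$ near $0$. Every monomial of $\xi$ involves every $q_e$, so $\int d\chi_R\wedge\xi\to0$ as $R\to\infty$.
\end{proof}

We call a $(k,k)$-form \emph{positive} if it is pointwise a sum of forms $i^{k^2}\sigma\wedge\bar\sigma$.

\begin{proposition}
\label{prop:criterion}
Let $n=\dim X$. The class of a closed, positive, tame $(n-2,n-2)$-form $\Theta$ is nef.
\end{proposition}

\begin{proof}
Let $Z$ be a subvariety of codimension two, possibly inside $D$. Choose a prime divisor $W\not\subset D$ containing $Z$, and a generically finite surjection $f:Y\to W$ with $Y$ smooth projective and $f^{-1}D$ normal crossing. Some prime divisor $E=\{s=0\}$ of $Y$ maps generically finitely onto $Z$. Let $\theta$ be the curvature of a smooth metric on $\mathcal O(E)$. Then
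$$\theta+dd^c\log(\|s\|^2+\epsilon)\geq\frac{\epsilon}{\|s\|^2+\epsilon}\,\theta .$$
Wedge with $f^*\Theta$ and integrate. By Lemma~\ref{lem:tame} the left side gives $E\cdot f^*[\Theta]$, a positive multiple of $Z\cdot[\Theta]$. The right side tends to zero with $\epsilon$ by dominated convergence.
\end{proof}

\begin{lemma}
\label{lem:fatou}
Let $\Theta$ be a closed, positive, tame form of bidimension $(k,k)$. Let $L$ be a nef line bundle with a smooth metric on $X\setminus D$ of curvature $\Omega\geq0$, whose local weights are bounded above near $D$. Then $\int\Omega^k\wedge\Theta\leq L^k\cdot[\Theta]$.
\end{lemma}

\begin{proof}
Let $A$ be a K\"ahler form. Write $\Omega+\epsilon A=\theta+dd^cu$, with $\theta$ a K\"ahler form in the class $L+\epsilon[A]$ and $u$ bounded above. For small $c>0$, the function $v=u+c\log\|s_D\|$ tends to $-\infty$ along $D$ and satisfies $\theta+dd^cv\geq\Omega$ off $D$. The regularized maxima of $v$ and $-j$ give smooth semipositive forms in this class that dominate $\Omega$ on larger and larger compact sets. Apply Lemma~\ref{lem:tame}, and let $j\to\infty$ and $\epsilon\to0$.
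\end{proof}

\section{Preliminaries on Schiffer variations and Green functions}
\label{sec:moduli}

From now on $g\geq5$ and $n=3g-3$. Let $\pi:\BM_{g,1}\to\BM_g$ be the universal curve, $\omega$ its dualizing sheaf and $\Delta\subset\BM_g$ the boundary. We write $\omega_1,\dots,\omega_g$ for normalized abelian differentials, $\tau$ for the period matrix and $Y=\operatorname{Im}\tau$, with inverse $(Y^{ab})$.

Take local coordinates $t_1,\dots,t_n$ on $\MM_g$, and a holomorphic function $z$ on an open set of the universal curve that gives a coordinate disc in each fiber. Since the Kodaira--Spencer map is an isomorphism, for each $w$ in the disc there is a unique vector field $S_w$ on the base with a lift $\hS_w$ that is holomorphic off $\{z=w\}$ and satisfies
$$\hS_wz=\frac1{w-z}+r(w,z),\qquad r\text{ holomorphic}.$$
This is the \emph{Schiffer variation} at $w$. We have $S_w=\sum\varphi_i(w)\partial_i$, where $\varphi_i(z)dz^2$ is the quadratic differential corresponding to $dt_i$. Put $S'_w=\partial_wS_w$. Subscripts on $r$ denote partial derivatives in its two arguments, evaluated on the diagonal unless arguments are shown.

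\begin{lemma}
\label{lem:bracket}
$[S,S']=\frac16S'''-rS''+(r_1-3r_2)S'+2(r_{12}-r_{22})S$.
\end{lemma}

\begin{proof}
Put $k(w,z)=\hS_wz$. The polar part of $[\hS_w,\hS_v]z$ at $z=v$ is $k(w,v)(v-z)^{-2}-2k_2(w,v)(v-z)^{-1}$, and similarly at $z=w$. A lifted vector field is determined by its polar parts, so
$$[S_w,S_v]=-k(w,v)S'_v-2k_2(w,v)S_v+k(v,w)S'_w+2k_2(v,w)S_w .$$
Differentiate in $v$ at $v=w$.
\end{proof}

Let $G$ be the Arakelov Green function of a smooth curve $C$, with the sign for which it is a positive semidefinite kernel. In a coordinate write
$$G(x,y)=-\log|x-y|+H(x,y),\qquad R(x)=H(x,x),\qquad\beta(x)=H_{12}(x,x).$$
The Arakelov metric on $\omega$ is $\|dz\|=e^R$. We use the classical formulas (see \cite{Fay})
\begin{equation}
\label{eq:rauch}
S_w\tau_{ab}=2\pi i\,\omega_a(w)\omega_b(w),\qquad
\beta(w)=\frac\pi2\sum Y^{ab}\omega_a(w)\omega_b(w)+(\text{holomorphic in }t,w).
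\end{equation}

Let $D=\sum\alpha_jx_j$ be a real divisor of degree zero, with a local coordinate at each point. Its \emph{potential} and \emph{energy} are
$$u=\sum\alpha_jG(\cdot,x_j),\qquad\cE(D)=\sum_{i\neq j}\alpha_i\alpha_jG(x_i,x_j)+\sum\alpha_j^2R(x_j).$$
If the points and their coordinates are carried along by $\hS_w$, then
\begin{equation}
\label{eq:schiffer}
\hS_w\cE(D)=-2\,\partial u(w)^2 .
\end{equation}
Indeed, $\hS_wu$ is harmonic on $C$ except for the pole $\partial u(w)/(w-z)$. Hence it equals $-2\,\partial u(w)\,\partial_wG(w,\cdot)$ up to a constant, and we evaluate on $D$.

Fix the constants
$$Q=\frac5{\sqrt6},\qquad\gamma=\frac4{\sqrt6},\qquad\alpha=-\frac6{\sqrt6},\qquad m=\frac{5g-8}2 .$$
Mumford's isomorphisms \cite{Mumford} read $\lambda^{12}\cong\langle\omega,\omega\rangle(\Delta)$ and $K_{\BM_g}(\Delta)\cong\lambda\otimes\langle\omega,\omega\rangle$, where $\langle\,,\rangle$ is the Deligne pairing. Therefore
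\begin{equation}
\label{eq:mumford}
K_{\BM_g}(\Delta)^{24}\cong\lambda^{12}\otimes\langle\omega,\omega\rangle^{25}\otimes\mathcal O(\Delta).
\end{equation}
The Hodge metric and the Deligne pairing of the Arakelov metric thus define a volume form $\rho\,|dt_1\cdots dt_n|^2$ on $\MM_g$. Near the boundary we replace $dt_e$ by $dq_e/q_e$ for each node $e$. Call a real divisor $\nu=\sum\alpha_jx_j$ \emph{neutral} if $\deg\nu=-Q(2g-2)$; note that this number equals $\alpha-\gamma m$. For such $\nu$ put
$$Z(\nu)=\rho\,\exp\Big(\sum_{i<j}\alpha_i\alpha_jG(x_i,x_j)+\sum_j\big(\tfrac12\alpha_j^2-Q\alpha_j\big)R(x_j)\Big).$$

\begin{lemma}
\label{lem:Z}
Over a small chart of $\BM_g$, let $\eta$ be a meromorphic section of $\omega$ whose divisor $\sum n_ky_k$ consists of disjoint sections in the smooth locus, with relative coordinates $\zeta_k$. There is a holomorphic unit $F$ such that, for all neutral $\nu$ disjoint from the $y_k$,
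$$Z(\nu)=|F|\,(\det Y)^{-1/2}\prod_e|q_e|^{1/12}\prod_j|\eta(x_j)|^{Q\alpha_j}\,\exp\big(\tfrac12\cE(\nu+Q\dv\eta)\big).$$
\end{lemma}

\begin{proof}
The function $\log|\eta|+R+\sum n_kG(\cdot,y_k)$ is a constant $c$ on each fiber. The generator $\sigma=\bigotimes d\zeta_k^{n_k}$ of $\langle\omega,\omega\rangle$ determined by $\eta$ has $\log\|\sigma\|=(2g-2)c+\sum n_kR(y_k)$. Let $c_k$ be the leading coefficient of $\eta$ at $y_k$. Eliminating $G(\cdot,y_k)$ from the energy gives
$$\log\frac{Z(\nu)}\rho=\tfrac12\cE(\nu+Q\dv\eta)+Q\sum\alpha_j\log|\eta(x_j)|+\frac{Q^2}2\Big(\sum n_k\log|c_k|+\log\|\sigma\|\Big).$$
By \eqref{eq:mumford}, $\rho$ equals $(\det Y)^{-1/2}\|\sigma\|^{-25/12}\prod|q_e|^{1/12}$ times the modulus of a unit. Finally, $Q^2/2=25/12$.
\end{proof}

Let $X$ be the centered Gaussian field on $C$ with covariance $G$. Let $M$ be the Gaussian multiplicative chaos $e^{\gamma X-\gamma^2\Ex X^2/2}\,e^{-2R}d^2x$. We use the following standard facts (see \cite{RV,BP}). The measure $M$ is the limit of its mollifications. The mass of a nonempty open set has finite moments of every order in $(-\infty,4/\gamma^2)=(-\infty,3/2)$. By Kahane's inequality, a bounded change of the covariance changes these moments by a bounded factor.

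\section{A closed positive form on $\MM_g$}
\label{sec:form}

For $p\in C$ put $M_p=e^{-4G(p,\cdot)}M$, and define
$$V(C,p)=\rho\,e^{8R(p)}\,\Ex\big[M_p(C)^{-m}\big]>0 .$$
The expression $V|dz|^{-8}|dt_1\cdots dt_n|^2$ is independent of the coordinates. For $I=\{i,j\}$ the Wronskian $W_I=\varphi_i\varphi_j'-\varphi_i'\varphi_j$ is a $5$-differential, and $S\wedge S'=\sum_IW_I\partial_I$, where $\partial_I=\partial_i\wedge\partial_j$. Let $\sigma_I$ be the contraction of $dt_1\wedge\dots\wedge dt_n$ with $\partial_I$. Then
\begin{equation}
\label{eq:theta}
\Theta=i^{(n-2)^2}\sum_{I,J}\Theta_{IJ}\,\sigma_I\wedge\bar\sigma_J,\qquad\Theta_{IJ}=\int_CV\,W_I\overline{W_J}\,d^2z,
\end{equation}
is a positive $(n-2,n-2)$-form on $\MM_g$. Wedging a $(2,2)$-form with $\Theta$ amounts to evaluating it on the planes $S_p\wedge S'_p$ and averaging over $p$. In this section we prove that $\Theta$ is closed.

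For neutral $\nu$ put $\Phi_\nu=\sum\alpha_jG(\cdot,x_j)-QR$. When we apply $\hS_w$ to $Z(\nu)$, the points and their coordinates are carried along.

\begin{lemma}
\label{lem:ward}
For $w$ outside the support of $\nu$,
$$\hS_w\log Z(\nu)+\sum_i\partial_i\varphi_i(w)+(r_1+2r_2)(w,w)=Q\,\partial^2\Phi_\nu(w)-\partial\Phi_\nu(w)^2-\beta(w).$$
\end{lemma}

\begin{proof}
Call the two sides $U$ and $T$. We show that $U-T$ is a quadratic differential in $w$ that is holomorphic in $(t,w)$ and independent of $\nu$. It is then a holomorphic $1$-form on $\MM_g$, and every such form vanishes for $g\geq5$ \cite[Theorem C]{FPT}.

Make an infinitesimal change of coordinate $z\mapsto z+\epsilon f(t,z)$. Then $S_w$ changes by $-\epsilon(fS'_w+2f'S_w)$. Apart from the terms of a quadratic differential, $\sum\partial_i\varphi_i$ therefore changes by $-\epsilon(S'_wf+2S_wf')$, where $S_w$ and $S'_w$ act on $t$ only. Apart from tensorial terms, $r(w,z)$ changes by
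$$\epsilon\,S_wf(z)-\epsilon\Big(\frac{2f'(w)-f'(z)}{w-z}-\frac{f(w)-f(z)}{(w-z)^2}\Big),$$
so $r_1+2r_2$ changes by $\epsilon(S'_wf+2S_wf')-\frac{13}6\epsilon f'''$. Thus the anomaly of $U$ is $-\frac{13}6\epsilon f'''$. The anomaly of $T$ is $-(\frac{Q^2}2+\frac1{12})\epsilon f'''$, the two terms coming from $R$ and from $\beta$. These agree.

Next choose a holomorphic $\eta$ with simple zeros $y_k$, away from $w$ and $\nu$, and coordinates with $\eta=\zeta_kd\zeta_k$. Let $u$ be the potential of $\nu+Q\dv\eta$ and put $\theta=\partial u$. Near $y_k$ write
$$\theta=-\frac Q{2\zeta_k}+\theta_k+\cdots,\qquad\hS_w\zeta_k=a_k+b_k\zeta_k+\cdots .$$
The points $y_k$ and their coordinates do not follow the flow. Correcting \eqref{eq:schiffer} for this, the derivative of $\frac12\cE(\nu+Q\dv\eta)$ is
$$-\theta(w)^2+\sum_k\big(\tfrac14Q^2b_k-Qa_k\theta_k\big).$$
Let $\dot\eta$ be the Lie derivative of $\eta$ along $\hS_w$. The function $\dot\eta/\eta$ equals $a_k/\zeta_k+2b_k+\cdots$ near $y_k$, and has polar part $(w-z)^{-2}+(\eta'/\eta)(w-z)^{-1}$ at $w$. The residue theorem for $\theta\dot\eta/\eta$ gives
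$$\sum_j\frac{\alpha_j}2\,\frac{\dot\eta}\eta(x_j)-\sum_ka_k\theta_k=\Big(\theta'-\theta\frac{\eta'}\eta\Big)(w)-Q\sum_kb_k .$$
Now differentiate the formula of Lemma~\ref{lem:Z} and use \eqref{eq:rauch}. Modulo holomorphic functions of $(t,w)$ that do not depend on $\nu$,
$$U\equiv-\theta^2+Q\Big(\theta'-\theta\frac{\eta'}\eta\Big)-\frac\pi2\sum Y^{ab}\omega_a\omega_b .$$
Since $\partial\Phi_\nu=\theta+\frac Q2\eta'/\eta$, the same congruence holds for $T$.
\end{proof}

For a function $F(t,z)$ put $\cS_wF=\sum\partial_i(\varphi_i(w)F)$. Let $\cS F$ and $\cS'F$ be the values of $\cS_wF$ and $\partial_w\cS_wF$ at $w=z$. With other primes denoting $\partial_z$, define
$$\cN F=\tfrac16F'''+(\cS F)'+\cS'F+(rF)''+\big((r_1-3r_2)F\big)'-2(r_{12}-r_{22})F .$$

\begin{lemma}
\label{lem:null}
Let $p$ have coordinate $z$, let $\nu$ be a real divisor of degree $-\gamma m$ away from $p$, and let $Z=Z(\alpha p+\nu)$. If $\nu$ and its coordinates are carried along by $\hS_w$ in the definition of $\cS_w$, then $\cN Z=0$.
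\end{lemma}

\begin{proof}
Since $Z|dz|^{-8}$ is invariant, carrying $p$ along as well adds $k(w,z)Z'-4k_2(w,z)Z$ to the derivative, where $k=\hS_wz$. Let $T_0+T_1(w-z)+\cdots$ be the regular part of $T(w)Z$ at $w=z$. By Lemma~\ref{lem:ward},
$$\cS Z=T_0-rZ'-(r_1-2r_2)Z,\qquad\cS'Z=T_1-r_1Z'-(r_{11}-r_{12}+2r_{22})Z .$$
On substitution all terms involving $r$ cancel, and $6\cN Z=(Z''+6T_0)'+6T_1$.

Let $j_0,j_1,j_2$ be the value and first two $w$-derivatives at $w=z$ of
$$\alpha\,\partial_w\big(\Phi_{\alpha p+\nu}(w)+\alpha\log|w-z|\big).$$
The definitions and $\alpha^2=6$ give $Z'=j_0Z$, $j_0'=j_1+6\beta$ and $j_1'=j_2+3\beta'$. Expanding $T$ and using $Q/\alpha=-5/6$, we find
$$6T_0=(j_1-j_0^2-6\beta)Z,\qquad6T_1=-(2j_2+2j_0j_1+6\beta')Z .$$
Hence $Z''+6T_0=2j_1Z$, whose derivative is $-6T_1$.
\end{proof}

\begin{proposition}
\label{prop:bpz}
The function $V$ is continuous, and $\cN V=0$ in the sense of distributions.
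\end{proposition}

\begin{proof}
Choose a smooth $\chi:\mathbb C\to[0,1]$ that vanishes on $|x|\leq1$, equals $1$ on $|x|\geq2$, and has every derivative $O(\chi^a)$ for each $a<1$. Put $f(x)=\chi((x-z)/\epsilon)$, extended by $1$ to $C$, and let $V_\epsilon=\rho\,e^{8R(p)}\Ex[M_p(f)^{-m}]$. Let $B$ be the disc of radius $2\epsilon$ about $p$. Since $e^{-4G(p,x)}=O(|x-z|^4)$, H\"older's inequality gives, locally uniformly in $(t,z)$,
\begin{equation}
\label{eq:small}
\Ex\big[M_p(f)^{-m-1}M_p(B)\big]=O(\epsilon^4).
\end{equation}
In particular $V_\epsilon\to V$ locally uniformly. It suffices to show that $V_\epsilon$ is smooth and $\cN V_\epsilon=O(\epsilon)$.

Fix $(t_0,z_0)$, and let $K$ be the complement in $C_{t_0}$ of the disc of radius $\epsilon/2$ about $z_0$. The flow of $y_1\hS_{z_0}+y_2\hS'_{z_0}$ embeds $K$ in nearby fibers, and $\cN$ at $(t_0,z_0)$ becomes a differential operator in $y=(y_1,y_2,z)$. Pull back to $K$ the field $\Phi_y=X+\alpha G(p,\cdot)-QR$, with $R$ computed in the transported coordinates. Its mean and covariance vary with $y$ by smooth functions $b_y$ and $\Gamma_y$. As $\gamma\alpha=-4$ and $\gamma Q=2+\gamma^2/2$, the measure $M_p$ is $e^{\gamma\Phi_y}d^2x$ renormalized in these coordinates, by a rule that does not depend on $y$.

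For a functional $F$ of the field on $K$ put $\langle F\rangle=\rho\,e^{8R(p)}\Ex[F(\Phi_y)]$, and let $DF$ be its functional derivative, a measure on $K$. By Gaussian integration by parts, a $y$-derivative acts on $\Ex[F(\Phi_y)]$ through the operator $(\partial_yb)(D)+\frac12(\partial_y\Gamma)(D,D)$. This applies to $F=M_p(f)^{-m}$: it holds for mollified fields, and passes to the limit because each $D^kF$ has total variation $O(F)$. It follows that for fixed $F$
$$\cN\langle F\rangle=\langle P(D)F\rangle,$$
where $P$ is a polynomial function of measures on $K$, with smooth kernels, independent of $F$.

To identify $P$, let $F$ be the renormalized exponential $\prod e^{\alpha_j\Phi(x_j)}$. Then $D$ acts as multiplication by $\nu=\sum\alpha_jx_j$. If $\deg\nu=-\gamma m$, then $\langle F\rangle=Z(\alpha p+\nu)$, so $P(\nu)=0$ by Lemma~\ref{lem:null}. By continuity, $P$ is divisible by $\deg\nu+\gamma m$. The corresponding operator kills $M_p(f)^{-m}$, because adding a constant $c$ to the field multiplies this functional by $e^{-\gamma mc}$.

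Hence the only surviving terms of $\cN V_\epsilon$ are those in which some derivative falls on $f$. On $K$, the derivatives $\partial_z,\partial_{y_1},\partial_{y_2}$ of $f$, $b_y$ or $\Gamma_y$ cost at most $\epsilon^{-1},\epsilon^{-2},\epsilon^{-3}$ respectively. The total cost of each term of $\cN$ is thus at most $\epsilon^{-3}$. Suppose a term contains $l\geq1$ factors $M_p(\partial^\bullet f)/M_p(f)$. By the choice of $\chi$ and H\"older's inequality, each is at most its cost times $O\big((M_p(B)/M_p(f))^{1/l}\big)$. So $\cN V_\epsilon=O(\epsilon)$ by \eqref{eq:small}. The same differentiation, with a holomorphic trivialization of the family over $K$ in all directions of the base, shows that $V_\epsilon$ is smooth.
\end{proof}

\begin{theorem}
\label{thm:closed}
The form $\Theta$ is continuous and closed.
\end{theorem}

\begin{proof}
Fix $j$ and put $\varphi=\varphi_j$. By Lemma~\ref{lem:bracket} and the Leibniz rule,
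$$\sum_i\partial_i(VW_{ij})=\varphi'\,\cS V-\varphi\,\cS'V+V\,[S,S']t_j=-\varphi\,\cN V+\partial_zB,$$
where $B=B_0\varphi+B_1\varphi'+B_2\varphi''$ and the distributions $B_k$ do not depend on $j$. Thus $\xi=V\sum_iW_{ij}\partial_i-B\partial_z$ has holomorphic divergence zero.

The local fields $\xi$ patch on the universal curve, as vector densities with values in an antiholomorphic line bundle. Indeed, two of them differ by $(E_0\varphi+E_1\varphi'+E_2\varphi'')\partial_z$, and this coefficient is killed by $\partial_z$ for every $j$. Quadratic differentials generate $3$-jets at every point, since $2g-2>4$. Hence $E_2$, $E_1$ and $E_0$ vanish in turn.

Multiply $\xi$ by $\overline{W_J}$ and integrate over the fibers. We obtain $\sum_i\partial_i\Theta_{ij,J}=0$, that is, $\partial\Theta=0$. Since $\Theta$ is real, it is closed.
\end{proof}

\section{A nef class on $\BM_g$}
\label{sec:boundary}

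We now show that $\Theta$ is tame. Constants in this section may depend on $g$ and on the chart. We express $V$ and $W_I$ in terms of a local generator of $\omega$ and the frame $dq_e/q_e,dt_j$ of $\Omega^1(\log\Delta)=\pi_*\omega^{2}$.

Fix a stable pointed curve with dual graph $\Gamma$, and let $d_v$ be the degree of the dualizing sheaf on the component $v$. If the marked point lies over a node $xy=q_e$ of the unpointed curve, then it lies on a rational bridge with $d_v=0$, and $e$ is divided into two edges with parameters $x$ and $y$. A real flow $(k_a)$ on the edges of $\Gamma$ is \emph{admissible} if it distributes $6$ units from the marked vertex in such a way that each vertex $v$ retains an amount $m_v\in[0,5d_v]$.

\begin{lemma}
\label{lem:flow}
For every admissible flow we have, near the given pointed curve,
$$V\leq C\,(\det Y)^{-1/2}\prod_{a\in E(\Gamma)}|q_a|^{(1-k_a^2)/12}.$$
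\end{lemma}

\begin{proof}
Put $s_v=(5d_v-m_v)/4\geq0$, so that $\sum s_v=m$. On each component with $d_v>0$ choose a coordinate disc, away from the nodes and the marked point, that extends over the family. Let $x_v$ be its center and $D_v$ a smaller concentric disc. Choose $\eta$ as in Lemma~\ref{lem:Z}, with divisor away from the discs and the marked point. Put $\nu=\alpha p-\gamma\sum s_vx_v$. We first claim that $V\leq CZ(\nu)$.

Let $\Phi=X+\alpha G(p,\cdot)-QR$, let $\Phi_v$ be its average over $\partial D_v$, and write $M_p(D_v)=e^{\gamma\Phi_v}N_v$. We have $M_p(C)^{-m}\leq\prod M_p(D_v)^{-s_v}$, so by the Cameron--Martin theorem
$$V\leq\rho\,e^{8R(p)}\,\Ex\big[e^{-\gamma\sum s_v\Phi_v}\big]\cdot\widetilde\Ex\Big[\prod N_v^{-s_v}\Big],$$
where $\widetilde\Ex$ refers to the tilted law. By neutrality and the mean value property, the first factor is a constant multiple of $Z(\nu)$. Under the tilted law, the mean of $\Phi$ is, up to a constant, $Q\log|\eta|$ plus the potential of $\nu+Q\dv\eta$, with each $x_v$ spread over $\partial D_v$.

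Let $\chi$ be a cutoff supported in the coordinate disc and equal to $1$ near $\overline{D_v}$. For $x,x'\in\overline{D_v}$, the function
$$G(x,\cdot)-G(x',\cdot)+\chi\log\Big|\frac{z-x}{z-x'}\Big|$$
has uniformly bounded oscillation on $C$. Indeed, its Laplacian is bounded, has integral zero and is supported in a fixed annulus. Its Dirichlet integral is therefore bounded, and elliptic estimates and the maximum principle apply. It follows that $\Phi-\Phi_v$ has bounded mean and covariance $-\log|x-y|+O(1)$ on $D_v$. By Kahane's inequality the negative moments of $N_v$ are bounded, and the claim follows.

Now let $D=\nu+Q\dv\eta$, with potential $u$. The degree of $\sqrt6\,D$ on $v$ is $m_v$, diminished by $6$ at the marked vertex. Hence there is a relative differential $\theta$ on the pointed family with the same simple poles and residues as $\partial u$, and with period $2\pi i\,k_a/(2\sqrt6)$ on the suitably oriented vanishing cycle of each edge $a$. This holds on the central fiber, where Kirchhoff's law is the only constraint, and surjectivity is an open condition. The energy $\cE(D)$ is the integral $\frac2\pi\int|\partial u|^2d^2z$, regularized at the poles. By Stokes' theorem, $\partial u$ is orthogonal to the holomorphic differential $\theta-\partial u$. So
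$$\cE(D)\leq\frac2\pi\int_{\mathrm{reg}}|\theta|^2d^2z=\sum_a\frac{k_a^2}6\,\ell_a+O(1),$$
and Lemma~\ref{lem:Z} completes the proof.
\end{proof}

Write $e\in I$ if $dq_e/q_e$ is one of the two members of the frame indexed by $I$.

\begin{proposition}
\label{prop:growth}
Near each fiber of $\pi$ we have $V|W_I|^2\leq C(\det Y)^{-1/2}\prod_{e\notin I}|q_e|^{1/16}$.
\end{proposition}

\begin{proof}
Call a component a \emph{tail} if it has arithmetic genus one and is attached at a single node. A component with $d_v=1$ is either a tail or a smooth rational curve attached at three nodes. Any other component of the unpointed curve can retain all $6$ units. An edge carrying at most $1/2$ contributes at most $|q_a|^{1/16}$ in Lemma~\ref{lem:flow}.

If $e\notin I$, then over $q_e=0$ both quadratic differentials in $I$ have at most simple poles at the node $e$. If $e$ attaches a tail, they are proportional on it. Hence
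\begin{equation}
\label{eq:tail}
\text{$W_I$ vanishes on a tail attached at $e\notin I$, over $q_e=0$.}
\end{equation}

First let $p$ be near a smooth point of a component $v$. If $d_v\geq2$, take the zero flow. If $v$ is rational and attached at three nodes, send $1/3$ through each. If $v$ is a tail attached at $e$, send $1$ through $e$. That edge contributes the factor $1$, and if $e\notin I$ then $q_e$ divides $W_I$ by \eqref{eq:tail}.

Next let $p$ be near a node $xy=q_e$. By symmetry assume $|y|\leq|x|$. Let $v$ and $v'$ be the components containing the branches $y=0$ and $x=0$. In the generator $dx/x$, the Wronskian is formed with $x\partial_x-y\partial_y$. Thus $W_I\in(x,y)$, and $W_I\in(x,y)^2$ if $e\notin I$. Send $6-k$ units toward $v$ and $k$ units toward $v'$. The two edges together contribute
$$|x|^{-2}\quad\text{if }k=1,\qquad\qquad|x|^{-39/16}|y|^{1/16}\quad\text{if }k=1/2 .$$
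There are three cases.
\begin{itemize}
\item If $e\in I$, take $k=1$. Then $|x|^{-2}|W_I|^2$ is bounded.
\item If $e\notin I$ and $v$ is a tail attached at $e$, take $k=1$. By \eqref{eq:tail}, $W_I\in y\cdot(x,y)$, so $|x|^{-2}|W_I|^2=O(|y|^2)=O(|q_e|)$.
\item Otherwise take $k=1/2$. Then $|x|^{-39/16}|y|^{1/16}|W_I|^2=O(|q_e|^{1/16})$.
\end{itemize}
It remains to pass on any excess at $v$. If $v\neq v'$, an excess occurs only in the third case with $v$ rational and attached at three nodes. We then send $1/2$ through another node. If $v=v'$, an excess occurs only when $v$ is a nodal tail, attached at some $e'$. We then send $1$ through $e'$, and if $e'\notin I$ then \eqref{eq:tail} gives an additional factor $q_{e'}$ in $W_I$.
\end{proof}

\begin{theorem}
\label{thm:nef}
The form $\Theta$ is tame on $\BM_g$, and $[\Theta]$ is nef.
\end{theorem}

\begin{proof}
The area of a fiber, measured with local generators of $\omega$, is $O(1+\sum\ell_e)$. So Proposition~\ref{prop:growth} gives
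\begin{equation}
\label{eq:bound}
|\Theta_{IJ}|\leq C\,\frac{1+\sum\ell_e}{(\det Y)^{1/2}}\prod_{e\notin I}|q_e|^{1/32}\prod_{e\notin J}|q_e|^{1/32}.
\end{equation}
The form $\sigma_I$ contains $dq_e/q_e$ exactly when $e\notin I$. Hence $\Theta$ is tame, and Theorem~\ref{thm:closed} and Proposition~\ref{prop:criterion} apply.
\end{proof}

\section{The effective cone of $\BM_g$ in codimension two}
\label{sec:cone}

Let $\lambda_H$ be the first Chern form of the Hodge bundle $\mathbb E$ with its Hodge metric. Give $\omega$ the quotient metric from $\pi^*\mathbb E\to\omega$ on $\MM_{g,1}$, and let $\Omega$ be its Chern form.

\begin{lemma}
\label{lem:integrals}
We have $\lambda^2\cdot[\Theta]=\int\lambda_H^2\wedge\Theta$ and $\kappa_2\cdot[\Theta]\geq\int\pi_*(\Omega^3)\wedge\Theta$.
\end{lemma}

\begin{proof}
Near the boundary, $Y=\sum\ell_eN_e+Y_0$ with $Y_0$ pluriharmonic. Here $N_e\geq0$ is nonzero exactly for nonseparating $e$, and $Y\geq c\,(1+\sum\ell_eN_e)$ for some $c>0$. In particular the weight $\log\sum Y^{ab}\omega_a\bar\omega_b$ of the metric on $\omega$ is bounded above. Since $\omega$ is nef and $\Omega\geq0$, the second assertion is Lemma~\ref{lem:fatou} applied to $\pi^*\Theta$.

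For the first, write $\lambda_H=\lambda_0+dd^cu$ with $\lambda_0$ smooth on $\BM_g$. Locally $u=-\log\det Y$ plus a smooth function. Then $\lambda_H^2-\lambda_0^2=d\xi$ with $\xi=d^cu\wedge(\lambda_H+\lambda_0)$. In $\xi$, each occurrence of $dq_e/q_e$ or its conjugate carries a factor $O(1/\ell_e)$ if $e$ is nonseparating and $O(|q_e|)$ if $e$ is separating. In $d\chi_R$, with $\chi_R$ as in Lemma~\ref{lem:tame}, it carries a factor $O(1/\ell_e)$. The fraction in \eqref{eq:bound} is $O(\prod_{\text{nonsep}}\ell_e^{1/2}\prod_{\text{sep}}\ell_e)$.

Consider a term of $d\chi_R\wedge\xi\wedge\Theta$. For each $e$, either $\Theta$ supplies a positive power of $|q_e|$, or both logarithmic differentials in $q_e$ come from $d\chi_R\wedge\xi$. So the term is $O(\prod\ell_e^{-3/2})$ times the logarithmic volume form, uniformly in $R$. This bound is integrable, and the support leaves every compact subset of $\MM_g$. Hence $\int\chi_R\,d\xi\wedge\Theta\to0$.
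\end{proof}

\begin{lemma}
\label{lem:pointwise}
On every plane $S_p\wedge S'_p$ we have $\pi_*(\Omega^3)\geq\frac12\lambda_H^2$. If $C$ is not hyperelliptic, then $\lambda_H^2>0$ on this plane.
\end{lemma}

\begin{proof}
A tangent vector to $\MM_g$ determines a symmetric bilinear form $A$ on $H^0(K_C)$, the derivative of the period matrix. Up to a fixed positive constant, the curvature of $\mathbb E$ on a unit vector $e$ is $\|A(e,\cdot)\|^2$, and $\lambda_H$ is its trace $\|A\|^2$. For $x\in C$ let $e_x$ be a unit vector orthogonal to $H^0(K_C-x)$. The curvature formula for a quotient gives $\Omega=P+\Psi$. Here $P\geq0$ is the curvature of $\mathbb E$ on $e_x$, which kills vertical vectors, and $\Psi\geq0$ restricts on $C$ to the Fubini--Study form of the canonical map. Therefore $\Omega^3\geq3P^2\wedge\Psi$.

By \eqref{eq:rauch}, if $p$ is a hyperelliptic Weierstrass point then $\lambda_H^2$ vanishes on the plane and there is nothing to prove. Otherwise the plane maps isomorphically onto the span of the orthonormal forms
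$$A_1=x_1\otimes x_1,\qquad A_2=(x_1\otimes x_2+x_2\otimes x_1)/\sqrt2,$$
where $x_1,x_2$ are obtained by orthonormalizing evaluation at $p$ and its derivative. Put $a=x_1(e_x)$ and $b=x_2(e_x)$. The Gram determinant of $A_1e_x=ax_1$ and $A_2e_x=(bx_1+ax_2)/\sqrt2$ is $|a|^4/2$. So on the plane
$$\pi_*(\Omega^3)\geq\frac32\Big(\int_C|a|^4\,\Psi\Big)\lambda_H^2 .$$
The set $\{|a|^2>1-t\}$ is a ball in $\mathbb P^{g-1}$ centered at the image of $p$. By Lelong's monotonicity, the canonical curve has at least as much area in this ball as a line through the center, namely $t$. Hence $\int_C|a|^4\Psi\geq\int_0^1(1-t)^2dt=1/3$.
\end{proof}

\begin{theorem}
\label{thm:lower}
For $g\geq5$ we have $0<\lambda^2\cdot[\Theta]\leq2\kappa_2\cdot[\Theta]$. In particular $s_2(g)\geq1/2$.
\end{theorem}

\begin{proof}
The inequalities follow from \eqref{eq:theta} and Lemmas~\ref{lem:integrals} and~\ref{lem:pointwise}. If $s<1/2$, then $s\lambda^2-\kappa_2$ is negative on $[\Theta]$, which is nef by Theorem~\ref{thm:nef}.
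\end{proof}

This bound has the right order of magnitude. In what follows, $C$ again denotes absolute constants, and $\kappa_1=12\lambda-\delta$ is ample.

\begin{theorem}
\label{thm:upper}
We have $s_2(g)\leq C$ for all $g\geq5$.
\end{theorem}

\begin{proof}
Since $\lambda$ is nef and big, each $s_2(g)$ is finite, and we may take $g$ large. Let $d=2g-2$ and $N=\lfloor4d/3\rfloor$. On $\BM_{g,N}$, let $K_j$ be the pullback of $\omega$ by the $j$th point and let $D_{jk}$ be the pullback of the diagonal divisor of $\BM_{g,2}$. Put $D=\sum_{j<k}D_{jk}$ and $L=2\sum K_j-D$. Evaluation at the marked points gives a map $\bigwedge^N\pi_*\omega^2\to\mathcal O(L)$. Let $F$ be the divisorial part of its zero scheme. The bundle $\pi_*\omega^2$ is nef \cite{Kollar}, so on a blowup $L-F$ becomes nef after subtracting an effective exceptional divisor. It follows that $(L-F)\cdot L\geq0$, and hence
\begin{equation}
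\label{eq:square}
L^2+F\cdot D\geq0 .
\end{equation}

On a smooth curve, a divisor of degree $N$ fails to impose independent conditions on $|2K|$ only if it lies in $|K+E|$ with $E$ effective. This happens in codimension at least $3g-2-N\geq2$. The map is also nonzero at the general point of the irreducible boundary divisor and of each rational tail divisor. So $F$ is supported on curves with two components, of genera $i$ and $g-i$. There the map is generically nonzero unless one side, say that of genus $i$, carries $a=3i-1+j$ points with $j>0$. In that case the points impose independent conditions on the twist of $\omega^2$ that moves degree $j$ to this side. Sections of the twist give sections of $\omega^2$ vanishing to order $j$ along this side. So the multiplicity in $F$ is at most $ja\leq a^2$.

Multiply \eqref{eq:square} by $d^{-N}K_1\cdots K_N$ and push forward to $\BM_g$. The term $L^2$ gives $A\kappa_1^2+B\kappa_2$, where $A$ is bounded and
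$$B=\frac{4N}d-\frac{4N(N-1)}{d^2}-\frac{N(N-1)}{2d^2}+\frac{N(N-1)(N-2)}{d^3}\longrightarrow-\frac8{27}.$$
The four summands come from $K_j^2$, $K_jD_{jk}$, $D_{jk}^2$ and $D_{jk}D_{jl}$. The term $F\cdot D$ gives at most
$$C\sum_{i=1}^{g-1}\Ex\Big[a^2\,\mathbf 1_{a\geq3i}\Big(\frac{a^2}{(2i-1)^2}+\frac{(N-a)^2}{(d-2i+1)^2}\Big)\Big]\,\kappa_1\delta_i,$$
where $\delta_i=\delta_{g-i}$ and $a$ is binomial with parameters $N$ and $(2i-1)/d$. The second fraction is at most $16/9$ when $a\geq3i$. The mean of $a$ is less than $8i/3$, so Chernoff's inequality bounds the expectations uniformly. Thus $\kappa_2\leq C(\kappa_1^2+\kappa_1\delta)=12C\kappa_1\lambda\leq144C\lambda^2$.
\end{proof}

Next we allow boundary terms of either sign. Say that a class $B$ is a \emph{boundary class with coefficients in $[-c,c]$} if it is a sum, over the components of $\Delta$, of pushforwards of divisor classes $D_i$ under the gluing maps, where each $D_i$ is a combination of the $\lambda$, $\psi$ and boundary classes of the factors with coefficients in $[-c,c]$.

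\begin{corollary}
\label{cor:coeff}
If $a\lambda^2-b\kappa_2+B$ is pseudoeffective, with $b>0$ and $B$ as above, then $b\leq2a+Cc/(\log g)^2$.
\end{corollary}

\begin{proof}
On each factor, $\kappa_1$ pulls back to $\kappa=12\lambda+\sum\psi_j-\delta$. The classes $\kappa-\psi_j$ and $\kappa-\lambda$ are nef, since $11\lambda-\delta$ is nef on the unpointed spaces \cite{CH}. There are at most two marked points, so $13\kappa-\delta$ is nef too. Thus $D_i\leq16c\,\kappa$, and
$$B\leq32c\,\kappa_1\delta\leq384c\,s_1(g)\,\lambda^2 .$$
Apply Theorem~\ref{thm:lower} and the bound $s_1(g)\leq C/(\log g)^2$ of \cite{BG}.
\end{proof}

\begin{corollary}
\label{cor:moving}
Every irreducible surface $\Sigma\subset\BM_g$ that meets $\MM_g$ satisfies $(g-1)\,\kappa_2\cdot\Sigma\leq72\,\lambda^2\cdot\Sigma$. Hence for $g\geq146$ the nef class $[\Theta]$ is not in the closed cone generated by such surfaces.
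\end{corollary}

\begin{proof}
The threefold $\pi^{-1}\Sigma$ is irreducible and carries the nef classes $\omega$ and $\kappa_1$. The Hodge index inequality $(\omega^2\kappa_1)^2\geq(\omega^3)(\omega\kappa_1^2)$ gives $\kappa_1^2\cdot\Sigma\geq(2g-2)\,\kappa_2\cdot\Sigma$. Moreover $144\lambda^2-\kappa_1^2=\delta(12\lambda+\kappa_1)$ is nonnegative on $\Sigma$. By Theorem~\ref{thm:lower}, $[\Theta]$ violates the resulting inequality when $g-1>144$.
\end{proof}

\end{document}
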